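\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Pos}{\mathrm{Pos}}
\newcommand{\R}{\mathrm{R}}
\newcommand{\B}{\mathrm{B}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\bP}{\mathbf{P}}
\DeclareMathOperator{\scal}{sc}
\DeclareMathOperator{\spt}{spt}

\title{Complete Computations of Concordance Classes of\\ Positive Scalar Curvature Metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

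\begin{document}
\maketitle

\begin{abstract}
We determine all concordance classes of collared positive scalar curvature metrics on a class of manifolds with boundary of dimension $6\le n\le 10$. Suppose that the fundamental groups $\Gamma$ of a spin manifold and $\Lambda$ of its boundary are poly-$\Z$, and that $H_p(\Gamma,\Lambda)=0$ for $p\le n-4$. If one such metric exists, then the concordance classes are in bijection with $\Omega^{\Spin}_{n+1}(\B\Gamma,\B\Lambda)$. In particular, for every odd $d$ there is a $6$-manifold with exactly $d$ classes. We prove a non-spin version, compute some infinite psc bordism groups in the presence of torsion, and find closed manifolds of each dimension from $5$ to $10$ whose group of concordance classes has rank exactly one. All results are unconditional.
\end{abstract}

\section{Introduction}

The classification problem for metrics of positive scalar curvature (psc) asks how many such metrics a given manifold carries, up to isotopy, concordance or bordism. Stolz showed that the concordance classes on a closed psc manifold of dimension $n\ge5$ are parametrised by an abelian group $\R_{n+1}$, which depends only on the fundamental group and the first two Stiefel--Whitney classes \cite{St95,St98}. Much is known about how large these groups, and the spaces of psc metrics themselves, must be; see \cite{BERW,ERW} and the recent papers \cite{FH,MWXYZ}. These results are lower bounds. They distinguish metrics, but do not show that a given list of metrics is exhaustive. The difficulty is that the Stolz group of the trivial group is unknown in every degree $\ge5$, and is not even known to have finite rank. It is a direct summand of the Stolz group of every closed spin manifold.

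The same is true of the results which use torsion in the fundamental group. Botvinnik and Gilkey \cite{BG} and Piazza and Schick \cite{PS} produced infinitely many bordism classes of psc metrics by means of $\rho$-invariants. Cecchini, Seyedhosseini and Zenobi \cite{CSZ} extended this to manifolds with boundary, where the metrics are collared but are not prescribed on the boundary. For this purpose they introduced the relative groups $\Pos_n$ and $\R_{n+1}$ which are the subject of this paper.

Our main result is that these groups can be computed completely in many cases. Let $M$ be a psc spin manifold of dimension $6\le n\le10$ with connected boundary $N$. Assume that $\Gamma=\pi_1(M)$ and $\Lambda=\pi_1(N)$ are poly-$\Z$ and that $H_p(\Gamma,\Lambda)=0$ for $p\le n-4$. Theorem \ref{thm:main} gives a bijection
$$\{\text{collared psc metrics on }M\}/\text{concordance}\;\cong\;\Omega^{\Spin}_{n+1}(\B\Gamma,\B\Lambda).$$
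The right hand side can be infinite cyclic, or cyclic of any odd order. The theorem also covers totally non-spin manifolds. It has a rational version which applies to closed non-orientable manifolds: for suitable torus bundles $E$ over the circle, the group of concordance classes on $S^2\times E$ has rank exactly one. To our knowledge, these are the first manifolds of dimension at least five for which a non-trivial set of concordance classes has been determined, and the first closed ones for which the rank is known.

Here is the idea. Using minimal hypersurfaces, we show that psc bordism behaves like a homology theory on classifying spaces of poly-$\Z$ groups. Its coefficients are mostly unknown. However, the unknown coefficients are paired with the homology of $(\Gamma,\Lambda)$ in low degrees, and this vanishes by assumption. What remains is psc bordism in dimension at most three. We compute it from the classification of psc $3$-manifolds and from explicit positively curved $4$-orbifolds. In particular we obtain $\R^{\Spin}_4(\mathrm{pt})\cong\Z$.

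The passage from a psc manifold to a stable hypersurface is due to Schoen and Yau \cite{SY}, and its homological form to Schick \cite{Sch}. Botvinnik and Kazaras \cite{BKa} showed, in the dimensions where minimisers are smooth, that it respects psc bordism; this is the closest precursor of Theorem \ref{thm:wang}. We use the bordism spectra of Quinn \cite{Q}, whose psc versions are studied by Frenck and Hertl \cite{FH}. The bound $n\le10$ comes only from the generic regularity theorem of \cite{CMSW}. We do not compute the Stolz groups of the trivial group in degrees $\ge5$, so the problem for closed orientable manifolds remains open.

Section 2 relates the relative Stolz groups to concordance. Section 3 collects what we need about minimal hypersurfaces. In Section 4 we compute psc bordism in low dimensions, and in Section 5 we prove the homological property mentioned above. The classification theorems and the examples are in the last section.

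\section{Relative Stolz groups and concordance}

Metrics are always collared near faces and bicollared near corners. If $B$ is a space over $\B\mathrm{O}$, a $B$-manifold is a compact manifold with a lift of its stable tangent bundle to $B$.

\begin{definition}
Let $B'\to B$ be a map over $\B\mathrm{O}$.
\begin{itemize}
\item $\Omega_m(B,B')$ is the bordism group of $m$-dimensional $B$-manifolds with a compatible $B'$-structure on the boundary.
\item $\Pos_m(B,B')$ is defined in the same way, with psc metrics on all cycles and bordisms. Thus a null-bordism of $X$ is a psc $B$-manifold $V$ with corner, with $\partial V=X\cup\partial_iV$ and a $B'$-structure on $\partial_iV$.
\item $\R_{m+1}(B,B')$ is the bordism group of cycles for $\Pos_m(B,B')$ together with a null-bordism in $\Omega_m(B,B')$.
\end{itemize}
If $B'=\varnothing$ we omit it. For $B=\B\Spin\times K$ we write $\Pos_m^{\Spin}(K)$, and so on.
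\end{definition}

In the spin case these are the groups of \cite[Section 2]{CSZ}. As there, each of the three theories has a long exact sequence of the pair, and there is an exact sequence
\begin{equation}\label{eq:stolz}
\cdots\to\Pos_{m+1}(B,B')\to\Omega_{m+1}(B,B')\to\R_{m+1}(B,B')\to\Pos_m(B,B')\to\cdots.
\end{equation}

\begin{remark}\label{rem:corner}
Near a corner, or near a hypersurface of a face along which the metric is a product, a psc metric has the form $h+b$ with $h$ psc and $b$ flat. Lengthening the collars is an isotopy and replaces $b$ by a large multiple. We may then change the second factor in a compact region, using a large multiple of any fixed metric, without losing positivity. Hence corners can be introduced and straightened. We use this freely, together with the fact that isotopic psc metrics are concordant.
\end{remark}

Let $M$ be a compact connected $n$-manifold whose boundary $N$ is connected or empty. Put $\Gamma=\pi_1(M)$ and $\Lambda=\pi_1(N)$, and let $w\colon\Gamma\to\Z/2$ be the orientation character. We always assume that the universal covers of $M$ and $N$ are either both spin or both non-spin, and we put $F=\B\Spin$ or $F=\B\SO$ accordingly. The tangential $2$-type of $M$ is the total space $B$ of a fibration
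$$F\longrightarrow B\longrightarrow\B\Gamma,$$
which is pulled back from the map of $\B\mathrm{O}$ to its second, respectively first, Postnikov stage. The tangential $2$-type $B'$ of $N$ is the pullback of $B$ to $\B\Lambda$. If $N$ is empty, we put $B'=\varnothing$ and read $H_*(\Gamma,\Lambda)$ as $H_*(\Gamma)$.

\begin{theorem}[Stolz \cite{St95,St98}; see also {\cite[Section 5]{RS}}]\label{thm:stolz}
Let $W$ be a compact connected manifold of dimension $m\ge5$ with tangential $2$-type $B$, and let $h$ be a psc metric on $\partial W$.
\begin{enumerate}
\item $h$ extends to a psc metric on $W$ if and only if $[W,h]=0$ in $\R_m(B)$.
\item If $g_0$ is such an extension, then $g\mapsto[W\times[0,1],\,g_0\cup g]$ is a bijection from the set of extensions, modulo concordance relative to the boundary, to $\R_{m+1}(B)$.
\end{enumerate}
\end{theorem}

\begin{definition}
Two psc metrics $g_0,g_1$ on $M$ are \emph{concordant} if they are the restrictions to the two ends of a psc metric on $M\times[0,1]$. The metric on $N$ is allowed to change. We write $\widetilde\pi_0\mathcal{R}^{\mathrm{sc}>0}(M,N)$ for the set of concordance classes. The metrics are \emph{bordant} if they define the same element of $\Pos_n(B,B')$.
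\end{definition}

The cylinder $M\times[0,1]$, with $g_0$ and $g_1$ on its ends, defines a class $\delta(g_0,g_1)\in\R_{n+1}(B,B')$. It vanishes for concordant metrics, and $\delta(g_0,g_1)+\delta(g_1,g_2)=\delta(g_0,g_2)$.

\begin{proposition}\label{prop:torsor}
Let $n\ge6$, or let $n\ge5$ and $N=\varnothing$. If $g_0$ is a psc metric on $M$, then $\delta(g_0,\cdot)\colon\widetilde\pi_0\mathcal{R}^{\mathrm{sc}>0}(M,N)\to\R_{n+1}(B,B')$ is a bijection.
\end{proposition}

\begin{proof}
We may assume $N\neq\varnothing$. Write $h_i=g_i|_N$. We use Theorem \ref{thm:stolz} and the exact sequence
$$\R_{n+1}(B')\to\R_{n+1}(B)\to\R_{n+1}(B,B')\xrightarrow{\partial}\R_n(B')\to\R_n(B),$$
with the sign of $\partial$ chosen so that $\partial\delta(g_0,g_1)=\delta(h_0,h_1)$.

Let $x\in\R_{n+1}(B,B')$. Choose a psc metric $h_1$ on $N$ with $\delta(h_0,h_1)=\partial x$. Since $\partial x$ maps to zero in $\R_n(B)$, we have $[M,h_1]=[M,h_0]=0$. So $h_1$ extends to a psc metric $g_1$. The class $x-\delta(g_0,g_1)$ comes from $\R_{n+1}(B)$, and we can make it vanish by changing the extension. This proves surjectivity.

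By additivity it remains to show that $\delta(g_0,g_1)=0$ implies that $g_0$ and $g_1$ are concordant. Since $\delta(h_0,h_1)=0$, there is a concordance $k$ on $N\times[0,1]$. The class $z=[M\times[0,1],\,g_0\cup k\cup g_1]\in\R_{n+1}(B)$ maps to $\delta(g_0,g_1)=0$, so it comes from $\R_{n+1}(B')$. By Theorem \ref{thm:stolz}(2) for $N\times[0,1]$, we can change $k$ so that $z=0$. Then $g_0\cup k\cup g_1$ extends over $M\times[0,1]$.
\end{proof}

Quinn's construction \cite{Q} turns a bordism theory into a functor to spectra, whose cells are manifolds with corners. For psc manifolds the required gluing condition comes from the rescaling in Remark \ref{rem:corner}; see \cite{FH} for a detailed treatment. We obtain a homotopy invariant functor $\bP$ from spaces over $\B\mathrm{O}$ to spectra, with $\pi_m\bP(B)=\Pos_m(B)$. The homotopy groups of the cofibre of $\bP(B')\to\bP(B)$ are the groups $\Pos_m(B,B')$. For a fibration $B\to K$ with fibres $B_x$ there is the assembly map \cite{Q,WW}
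\begin{equation}\label{eq:asm}
\operatorname*{hocolim}_{x\in K}\bP(B_x)\longrightarrow\bP(B).
\end{equation}
The homotopy groups of its source are computed by a spectral sequence with $E^2_{p,q}=H_p(K;\Pos_q(B_x))$, and likewise for pairs. Forgetting the metrics maps it to the Atiyah--Hirzebruch spectral sequence for $\Omega_*$.

\section{Preliminaries on minimal hypersurfaces}

We refer to \cite{Si83} for the compactness theorems, the monotonicity formula, the constancy theorem and Allard's theorem. We also need Simon's strict maximum principle \cite{Si87}: if two nested sets have locally mass minimising boundaries, then connected components of these boundaries are equal or disjoint. The following theorem is classical for $m\le7$. It is proved in \cite{Sm} for $m=8$, in \cite{CMS} for $m=9,10$ and in \cite{CMSW} for $m=11$.

\begin{theorem}\label{thm:generic}
Let $(Z,g)$ be a closed oriented Riemannian manifold of dimension $m\le11$ and let $\alpha\in H_{m-1}(Z;\Z)$. There are metrics $g_j\to g$ in $C^\infty$ and $g_j$-mass minimising cycles in $\alpha$ which are sums of disjoint smooth closed hypersurfaces with multiplicities.
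\end{theorem}

We need a version which allows a boundary and some non-orientability. For a compact manifold $X$ put $X^+=X\cup\partial X\times[0,1]$ and $X^\infty=X\cup\partial X\times[0,\infty)$, with the product metric on the cylinder.

\begin{lemma}\label{lem:smooth}
Let $(X,g)$ be compact of dimension $3\le m\le11$. Let $\theta\colon(X,\partial X)\to(S^1,*)$ be a map whose associated infinite cyclic cover is orientable. Let $\alpha\in H_{m-1}(X;\Z^w)$ be dual to $\theta$, and let $\mu$ be the least mass of a cycle in $\alpha$. Then there are metrics $g'$ on $X^\infty$, arbitrarily $C^\infty$-close to $g$ and equal to $g$ outside $X^+$, for which $\alpha$ is represented by a smooth closed co-oriented stable minimal hypersurface in $X^+$, with multiplicities, whose mass is arbitrarily close to $\mu$.
\end{lemma}

\begin{proof}
We may assume $\alpha\ne0$. Let $T$ be a mass minimising cycle in $\alpha$, with twisted integer coefficients, supported in $X$. It also minimises in $X^\infty$, since the retraction onto $X$ is $1$-Lipschitz.

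We first show that $\spt T$ has an orientable neighbourhood. On the infinite cyclic cover, with deck generator $\tau$, the lift of $T$ is the boundary of an integer valued function $v$ of locally bounded variation with $v\circ\tau=v+1$. It is the sum of the locally minimising boundaries $\partial\{v\ge j\}$, and their masses add up. By monotonicity only finitely many of them meet a given ball. So $v$ is locally bounded, and by equivariance each $\partial\{v\ge j\}$ has compact support. By the strict maximum principle, every component of the preimage of $\spt T$ is a component of one of these supports. It is therefore compact, and hence disjoint from its translates. Thus a neighbourhood of $\spt T$ lifts to the cover.

Let $U$ be a compact orientable smooth neighbourhood of $\spt T$ in the interior of $X^+$, and let $Z$ be its double. Choose a smooth map $r\colon Z\to U$ which is the identity near $\spt T$, and a smooth function $\psi\ge0$ on $Z$ with zero set $\spt T$. For small $\varepsilon>0$, choose a metric $\hat g$ on $Z$ which equals $(1+\varepsilon\psi)g$ on a fixed neighbourhood $U_1$ of $\spt T$ and satisfies $\hat g>r^*g$ away from $\spt T$. If $T'$ is homologous to $T$ in $Z$, then
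$$\mathbf M_{\hat g}(T')\ge\mathbf M_g(r_*T')\ge\mu=\mathbf M_{\hat g}(T).$$
The first inequality is strict unless $\spt T'\subset\spt T$. So all $\hat g$-minimisers are supported in $\spt T$.

Theorem \ref{thm:generic} gives metrics $\hat g_j\to\hat g$ and smooth minimisers $T_j$. By compactness and monotonicity, their supports eventually lie in any given neighbourhood of $\spt T$. There $T_j=r_*T_j$ represents $\alpha$. Take $g'=g+\chi(\hat g_j-g)$, where $\chi$ is a fixed cut-off function supported in $U_1$ and equal to $1$ near $\spt T$, with $\varepsilon$ small and $j$ large.
\end{proof}

Let $(\Sigma,h)$ be a closed two-sided stable minimal hypersurface in $(X,g)$. The second variation formula and the Gauss equation give the inequality of \cite{SY},
\begin{equation}\label{eq:stab}
\int_\Sigma\big(2|\nabla f|^2+\scal_h f^2\big)\ \ge\ \int_\Sigma\scal_g f^2 .
\end{equation}

\begin{lemma}\label{lem:neck}
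If $g$ is psc and $\dim\Sigma\ge2$, then $g$ is isotopic through psc metrics, by an isotopy supported near $\Sigma$, to a metric which is a product near $\Sigma$.
\end{lemma}

\begin{proof}
By \eqref{eq:stab} there is a function $u>0$ on $\Sigma$ with $P:=\scal_h-2\Delta u/u>0$. This is the scalar curvature of the warped cylinder $h+u^2dr^2$, as in \cite{GL83}. We first insert a long piece of this cylinder.

Choose a function $t$ vanishing on $\Sigma$ with $|\nabla t|=1/u$ there. Its gradient lines give coordinates in which $g=h_t+u^2dt^2$, where now $u=1/|\nabla t|$. Define $P$ on each level set by the same formula as before; it is positive for small $|t|$. If $A$ and $H$ are the second fundamental form and mean curvature of the level sets, then $\scal_g=P-H^2-|A|^2-2\partial_tH/u$. So for $0<\sigma(t)\le1$ the metric $h_t+\sigma^{-1}u^2dt^2$ has scalar curvature
$$(1-\sigma)P+\sigma\scal_g-\sigma'H/u.$$
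We have $|H|\le C|t|$. Choose a logarithmic cut-off $\sigma_0$ which is $0$ near $t=0$, is $1$ outside a small interval, and has $|t\sigma_0'|$ small. Then $\sigma=\lambda+(1-\lambda)\sigma_0$ gives a psc metric for every $\lambda\in(0,1]$. In the coordinate $r=t/\sqrt\lambda$, these metrics converge to $h+u^2dr^2$ on compact sets as $\lambda\to0$. After a further small perturbation, the metric equals $h+u^2dr^2$ for $|r|\le\ell$, with $\ell$ as large as we like.

Put $d=\dim\Sigma$ and $\omega=\log u$. For $s\in[0,1]$ let $h^s=e^{2s\omega/(d-1)}h$ and $u_s=e^{(1-s)\omega}$. The scalar curvature of $h^s+u_s^2dr^2$ is
$$e^{-2s\omega/(d-1)}\big(\scal_h-2\Delta\omega-c(s)|\nabla\omega|^2\big),\qquad c(s)=2(1-s)^2+\tfrac{d-2}{d-1}(2s-s^2).$$
It is positive, because $c(s)\le2$ and $P=\scal_h-2\Delta\omega-2|\nabla\omega|^2$. Let $\beta\colon\RR\to[0,1]$ be supported in $(-1,1)$ and equal to $1$ near $0$. Substitute $s=s_0\beta(r/\ell)$ and let $s_0$ run from $0$ to $1$. The derivatives in $r$ change the scalar curvature by $O(\ell^{-2})$, so for large $\ell$ this is an isotopy of psc metrics. It ends with $h^1+dr^2$ near $r=0$.
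\end{proof}

\begin{lemma}\label{lem:conformal}
Let $Y$ be a complete manifold of dimension $m\ge3$ which is a psc cylinder outside a compact set. Put $a=4\frac{m-1}{m-2}$ and $\mathcal Q(f)=\int_Y(a|\nabla f|^2+\scal f^2)$. If $\mathcal Q(f)\ge c\int_Y f^2$ for some $c>0$ and all compactly supported $f$, then $Y$ has a psc metric which agrees with the given one outside a compact set.
\end{lemma}

\begin{proof}
The operator $L=-a\Delta+\scal$ is invertible on $L^2$. Choose a smooth $\phi>0$ which equals $\scal$ outside a compact set, and solve $Lv=\phi-\scal$ with $v\in L^2$. By elliptic estimates, $v$ and its derivatives tend to zero at infinity. Then $L(1+v)=\phi>0$. The negative part of $1+v$ has compact support, and testing against it shows that it vanishes. So $1+v>0$ by the strong maximum principle. Cutting off $v$ sufficiently far out gives $u>0$ with $Lu>0$ and $u=1$ near infinity. Multiply the metric by $u^{4/(m-2)}$.
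\end{proof}

\section{Psc bordism in low dimensions}

By Perelman's work \cite{Pe}, a closed connected orientable psc $3$-manifold is a connected sum of spherical space forms and copies of $S^1\times S^2$. Its space of psc metrics is path connected by \cite{BK}, which strengthens \cite{Ma}. So its psc bordism class does not depend on the metric.

\begin{proposition}\label{prop:low}
We have $\Pos^{\Spin}_q(\mathrm{pt})=\Pos^{\SO}_q(\mathrm{pt})=0$ for $q\le3$. Moreover, $\Pos_q^{\Spin}(\B\Z/2)=0$ for $q\le2$, and $\Pos_3^{\Spin}(\B\Z/2)$ is infinite cyclic, generated by $\RR P^3$.
\end{proposition}

\begin{proof}
There are no psc manifolds of dimension $\le1$. Every psc metric on $S^2$ is isotopic to a round one, which bounds a psc disc. Oriented $3$-manifolds are spin. So it suffices to consider a closed spin psc $3$-manifold $Y$ with a class $a\in H^1(Y;\Z/2)$. The bordisms below carry the zero class whenever $a=0$.

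The trace of a connected sum is a psc bordism \cite{GL80,Ga}. The manifold $S^1\times S^2$ bounds $S^1\times D^3$, over which all the structures extend. Hence we may assume $Y=S^3/H$.

Our bordisms come from quotients of the round $S^5$ by one-dimensional compact groups of isometries with finite stabilisers. These $4$-orbifolds have positive curvature by O'Neill's formula. The Gromov--Lawson construction at a point is equivariant. So if the singular points are isolated, removing small balls around them gives a psc bordism between their links.

\smallskip\noindent\emph{Step 1: reduction to lens spaces.}
Suppose that $H$ is not cyclic. After conjugation in $\mathrm{O}(4)$ we have $H\subset\mathrm U(2)$ \cite{Sc}. Let $H_0$ be the subgroup of scalar matrices in $H$, and let $z$ be its order. The Hopf fibration induces a Seifert fibration of $Y$ over $S^2/(H/H_0)$. The group $H/H_0\subset\SO(3)$ is not cyclic, since otherwise $H$ would be abelian and hence cyclic. So there is an exceptional fibre of order two.

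Let $S^1\times H$ act on $S^5\subset\C^2\times\C$ by $(\lambda,\gamma)(x,y)=(\lambda\gamma x,\lambda^zy)$. Modulo the kernel of the action, the stabiliser of $(x,y)$ is trivial if $x,y\ne0$, and is $H$ if $x=0$. If $y=0$, it is the cyclic stabiliser of $[x]\in\C P^1$ in $H/H_0$. So the quotient has isolated singular points. One link is $Y$ and the others are lens spaces. The resulting bordism is
$$Y\times[0,1]\ \cup_{P\times S^1}\ P\times D^2,$$
where $P$ is the base of the Seifert fibration with discs around the cone points removed.

On the boundary torus of a neighbourhood of the exceptional fibre of order two, the regular fibre is congruent to the meridian modulo $2$. The value of $a$ on an embedded curve in a torus depends only on the class of the curve modulo $2$. The same holds for the induced spin structure. So on the regular fibre $a$ vanishes and the spin structure bounds, and both extend over $P\times D^2$.

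\smallskip\noindent\emph{Step 2: a relation between lens spaces.}
Fix a spin structure and a class $a$ on $T=\RR^2/\Z^2$. The spin structure gives a function $q\colon H_1(T;\Z/2)\to\Z/2$, vanishing on bounding curves, with $q(x+y)=q(x)+q(y)+x\cdot y$. Call a primitive vector $v\in\Z^2$ \emph{admissible} if $q(v)=a(v)=0$. This means that both structures extend over the solid torus with meridian $v$. For independent admissible $v,v'$, let $[v,v']$ be the class of the lens space obtained by attaching the corresponding solid tori to the two ends of $T\times[0,1]$. Every lens space with a spin structure and a class $a$ arises in this way, and $[v',v]=-[v,v']$.

Let $v_1,v_2,v_3$ be admissible and pairwise independent. Let $K$ be the kernel of the homomorphism $T^3\to T$ given by $e_i\mapsto v_i$, acting on $S^5\subset\C^3$. It meets each coordinate circle trivially and each coordinate $2$-torus in a finite group. So $S^5/K$ is smooth away from the images of the three coordinate axes. Removing balls around these three points leaves the product of $T$ with a hexagon, with three thickened solid tori of meridians $v_1,v_2,v_3$ attached along alternate sides. The structures extend over this manifold, so
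\begin{equation}\label{eq:three}
[v_1,v_3]=[v_1,v_2]+[v_2,v_3].
\end{equation}

\smallskip\noindent\emph{Step 3: induction on the order.}
In a suitable basis, $v=(1,0)$ and $v'=(c,d)$ with $d\ge1$ and $|c|\le d/2$. If $d\ge3$, then $0<|c|<d/2$. The vector $v''=(\operatorname{sign}c,2)$ is congruent to $v$ modulo $2$ and hence admissible. By \eqref{eq:three}, $[v,v']$ is a sum of classes of lens spaces whose fundamental groups have orders $2$ and $d-2|c|<d$. If $d=1$, the lens space is $S^3$, which bounds.

It remains to treat $v'=(1,2)$, which gives $\RR P^3$. The function $q$ vanishes on exactly one of $(0,1)$ and $(1,1)$. If $a=0$, this vector is admissible and has determinant $\pm1$ with both $v$ and $v'$. Then $[v,v']=0$ by \eqref{eq:three}, which proves the first statement.

If $a\ne0$, the reflection $(x,y)\mapsto(y-x,y)$ preserves $\pm v$, $v'$ and $a$, and interchanges the two possibilities for $q$. So the two resulting classes are negatives of each other, and $\Pos_3^{\Spin}(\B\Z/2)$ is generated by $\RR P^3$. The Dirac $\eta$-invariants of the round $S^3$ and $\RR P^3$ are $0$ and $\pm\frac14$. Thus the $L^2$-$\rho$-invariant, a homomorphism from this group to $\RR$ \cite{PS}, is non-zero on the generator.
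\end{proof}

\begin{remark}\label{rem:four}
The map $\Pos_4\to\Omega_4\cong\Z$ is zero in the spin case, by the Lichnerowicz theorem. In the oriented case it is onto, because of $\C P^2$. Hence $\R_4^{\Spin}(\mathrm{pt})\cong\Z$, generated by the $K3$ surface, and $\R_4^{\SO}(\mathrm{pt})=0$. Oriented psc null-bordisms of space forms can also be obtained from the scalar-flat ALE metrics in \cite{LV}. Step 3 is a spin variant of the Hirzebruch--Jung algorithm.
\end{remark}

\section{Psc bordism over poly-$\Z$ groups}

Let $B$ be a space over $\B\mathrm O$ and let $B\to S^1$ be a fibration with fibre $B_0$. Transporting a closed psc $B_0$-manifold once around the circle defines
$$s\colon\Pos_{m-1}(B_0)\longrightarrow\Pos_m(B,B_0),\qquad[\Sigma]\longmapsto[\Sigma\times[0,1]].$$

\begin{theorem}\label{thm:wang}
If $w_1$ vanishes on $B_0$, then $s$ is surjective for $m\le11$ and injective for $m\le10$.
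\end{theorem}

\begin{proof}
For a $B$-manifold we write $\theta$ for the map to $S^1$. The associated infinite cyclic cover is orientable, so Lemma \ref{lem:smooth} applies. For $m\le2$ both groups vanish, since the only connected cycles are $S^2$ and $\RR P^2$, on which $\theta$ is null-homotopic. Let $m\ge3$.

\smallskip\noindent\underline{Claim A:} $s$ is surjective for $m\le11$.

Let $X$ be a cycle for $\Pos_m(B,B_0)$. By Lemmas \ref{lem:smooth} and \ref{lem:neck}, after lengthening the collar and applying an isotopy, the metric is a product near a closed hypersurface $\Sigma$ dual to $\theta$. Here we have replaced components with multiplicity by parallel copies. The map $\theta$ is homotopic, relative to $\partial X$, to the collapse map of a product neighbourhood $\Sigma\times[0,1]$. After lifting this homotopy to $B$, the complement of the neighbourhood maps to $B_0$.

In the cylinder $X\times[0,1]$, introduce a corner along the boundary of this neighbourhood in $X\times\{1\}$, and straighten the corner along $\partial X\times\{1\}$. The result is a psc bordism from $X$ to $\Sigma\times[0,1]$ whose internal boundary is a $B_0$-manifold. So $[X]=s[\Sigma]$.

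\smallskip\noindent\underline{Claim B:} $s$ is injective for $m\le10$.

Let $V$ be a psc null-bordism of $\Sigma_0\times[0,1]$. It has dimension $m+1\le11$. Choose $\kappa>0$ with $\scal_V\ge2\kappa$; then also $\scal_{\Sigma_0}\ge2\kappa$. Join two copies of $V$ by a long neck:
$$X_L=V\ \cup\ \Sigma_0\times[0,1]\times[0,L]\ \cup\ V.$$
The manifold $X_L^\infty$ contains the product $\Sigma_0\times\RR\times[0,L]$, with coordinates $(y,r,t)$. A regular level set of $\theta$ shows that the least mass in the dual class is at most $A_0L+C$, where $A_0=\operatorname{vol}\Sigma_0$ and $C$ does not depend on $L$. Lemma \ref{lem:smooth} gives a hypersurface $\Sigma_L$ in this class, of mass at most $A_0L+C+1$ in the original metric. It is minimal and stable for a perturbed metric with $\scal\ge\kappa$. We let the perturbations tend to zero in $C^\infty$ as $L\to\infty$.

Each line $\{y\}\times\RR\times\{t\}$ has intersection number one with $\Sigma_L$. So the mass of $\Sigma_L$ in a slab $t_0<t<t_0+\ell$ is at least $A_0\ell$. Fix a large $\ell$. By the pigeonhole principle, there are slabs in which the mass tends to $A_0\ell$ as $L\to\infty$. Translate them to $0<t<\ell$. The Jacobian of the projection along $r$ is $|\langle\nu,\partial_r\rangle|$, where $\nu$ is the unit normal. Hence the integral of $1-|\langle\nu,\partial_r\rangle|$ over this part of $\Sigma_L$ tends to zero.

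The coordinate $r$ is uniformly bounded on the $\Sigma_L$. So a subsequence converges in the slab to a stationary integral varifold whose tangent planes are orthogonal to $\partial_r$, and whose projection has density one. Its part in $\{r<c\}$ is stationary for every $c$. By the constancy theorem, the projection of this part has locally constant integer density. Therefore, over each component of $\Sigma_0$, the limit is a single slice $r=\mathrm{const}$ with multiplicity one. By Allard's theorem and elliptic regularity, the part of $\Sigma_L$ with $1\le t\le\ell-1$ is eventually a graph of multiplicity one, and converges smoothly to these slices.

Let $Y$ be the part of $\Sigma_L$ on the side of $\{t=\ell-1\}$ which contains the first copy of $V$. Replace closed components with multiplicity by parallel copies. Then $\partial Y\cong\Sigma_0$. The side in question is a copy of $V$ with longer collars, and $Y$ is dual to $\theta\in H^1(V,\partial_iV)$. After an isotopy of $Y$, we may assume that its collapse map agrees with $\theta$ on $\partial V$. The map $H^1(V,\partial V)\to H^1(V,\partial_iV)$ is injective, because $H^0(\partial V,\partial_iV)=0$. So the two maps are homotopic relative to $\partial V$. Lifting the homotopy shows that $Y$ has a $B_0$-structure extending that of $\Sigma_0$.

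It remains to find the metric. Change the induced metric of $Y$ slightly in $\ell/2\le t\le\ell-1$, so that it ends in the exact cylinder over $\Sigma_0$, and extend this cylinder to infinity. For large $L$, the scalar curvature is at least $\kappa$ where $t\ge1$. Choose functions $\varphi_1,\varphi_2$ with $\varphi_1^2+\varphi_2^2=1$ and gradients $O(1/\ell)$, such that $\varphi_2$ is supported in $\{t\ge1\}$ and $\varphi_1$ vanishes on $\{t\ge\ell/2\}$. In the notation of Lemma \ref{lem:conformal}, $\mathcal Q(\varphi_if)\ge\kappa\int\varphi_i^2f^2$ for $i=1,2$. For $i=1$ this follows from \eqref{eq:stab}, and for $i=2$ from the pointwise bound. Thus
$$\mathcal Q(f)=\sum_i\mathcal Q(\varphi_if)-a\sum_i\int|\nabla\varphi_i|^2f^2\ \ge\ \big(\kappa-O(\ell^{-2})\big)\int f^2.$$
If $\ell$ was chosen large enough, Lemma \ref{lem:conformal} makes $Y$ a psc null-bordism of $\Sigma_0$.
\end{proof}

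A group is poly-$\Z$ if it has a finite subnormal series with infinite cyclic quotients. Subgroups of poly-$\Z$ groups are poly-$\Z$.

\begin{corollary}\label{cor:asm}
Let $\Lambda\to\Gamma$ be a homomorphism of poly-$\Z$ groups. Let $B$ be a space over $\B\mathrm O$ with a fibration $B\to\B\Gamma$, and let $B'$ be its pullback to $\B\Lambda$, or empty. Assume that $w_1$ is the reduction of a class in $H^1(\Gamma;\Z)$. Then the assembly map with target $\Pos_m(B,B')$ is bijective for $m\le10$ and surjective for $m=11$.
\end{corollary}

\begin{proof}
Call a map of spectra $11$-connected if its cofibre has no homotopy in degrees $\le11$. This property is preserved by composition and by homotopy colimits, including cofibres. So it suffices to show that \eqref{eq:asm} is $11$-connected for $K=\B\Gamma$. We use induction on the Hirsch length; the case of the trivial group is clear.

Choose a surjection $\Gamma\to\Z$ such that $w_1$ vanishes on its kernel $\Gamma_0$. Let $B_0$ be the homotopy fibre of $B\to S^1$. The assembly map factors as
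$$\operatorname*{hocolim}_{S^1}\ \operatorname*{hocolim}_{x\in\B\Gamma_0}\bP(B_x)\longrightarrow\operatorname*{hocolim}_{S^1}\bP(B_0)\longrightarrow\bP(B).$$
The first map is $11$-connected by induction. The middle term is a mapping torus, whose quotient by $\bP(B_0)$ is the suspension of $\bP(B_0)$. On the homotopy groups of the quotients by $\bP(B_0)$, the second map induces $s$. So it is $11$-connected by Theorem \ref{thm:wang}.
\end{proof}

\section{Geometric applications}

We return to a compact connected $n$-manifold $M$ with boundary $N$, and to the notation of Section 2. Recall that the universal covers of $M$ and $N$ are assumed to be both spin or both non-spin.

\begin{theorem}\label{thm:main}
Suppose that $N$ is connected and $6\le n\le10$, or that $N$ is empty and $5\le n\le10$. Let $S$ be a subring of $\Q$. Assume that
\begin{itemize}
\item $M$ admits a psc metric;
\item $\Gamma$ and $\Lambda$ are poly-$\Z$, and $w$ lifts to a homomorphism $\Gamma\to\Z$;
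\item $H_p(\Gamma,\Lambda;\Z^w)\otimes S=0$ for $p\le n-4$.
\end{itemize}
Then $\Pos_n(B,B')\otimes S=0$, and the group $\R_{n+1}(B,B')\cong\widetilde\pi_0\mathcal R^{\mathrm{sc}>0}(M,N)$ satisfies
$$\R_{n+1}(B,B')\otimes S\cong
\begin{cases}
\Omega_{n+1}(B,B')\otimes S&\text{if the universal covers are spin,}\\
H_{n+1}(\Gamma,\Lambda;\Z^w)\otimes S&\text{otherwise.}
\end{cases}$$
In particular, if $M$ is spin and $S=\Z$, then all psc metrics on $M$ are bordant, and their concordance classes are in bijection with $\Omega_{n+1}^{\Spin}(\B\Gamma,\B\Lambda)$.
\end{theorem}

\begin{proof}
The bijection with $\R_{n+1}(B,B')$ is Proposition \ref{prop:torsor}. From now on all groups are tensored with $S$.

The action of $\Gamma$ on $\Pos_q(F)$ and $\Omega_q(F)$ factors through $\pi_1(\B\mathrm O)=\Z/2$, whose generator reverses the structure and so acts by $-1$. Hence the two spectral sequences of Section 2 have the form
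$$E^2_{p,q}=H_p(\Gamma,\Lambda;\Z^w\otimes\Pos_q(F)),\qquad\bar E^2_{p,q}=H_p(\Gamma,\Lambda;\Z^w\otimes\Omega_q(F)).$$
Both vanish for $p\le n-4$, by the universal coefficient theorem. The first also vanishes for $q\le3$, by Proposition \ref{prop:low}. So it is zero in total degree $n$, and only $E^2_{n-3,4}$ can be non-zero in total degree $n+1$. By Corollary \ref{cor:asm}, $\Pos_n(B,B')=0$ and $\Pos_{n+1}(B,B')$ is a quotient of $E^2_{n-3,4}$.

Put $\mathcal H=H_{n-3}(\Gamma,\Lambda;\Z^w)$. By \eqref{eq:stolz}, $\R_{n+1}(B,B')$ is the cokernel of the composition
$$\mathcal H\otimes\Pos_4(F)\longrightarrow\mathcal H\otimes\Omega_4(F)=\bar E^2_{n-3,4}\longrightarrow\Omega_{n+1}(B,B'),$$
in which the second map is the edge homomorphism. We now use Remark \ref{rem:four}. If $F=\B\Spin$, the first map is zero, which proves the theorem in this case.

If $F=\B\SO$, the first map is onto. Since $\Omega_q^{\SO}=0$ for $1\le q\le3$, the cokernel is $\bar E^\infty_{n+1,0}$. Every differential out of this position lands in a row $1\le q\le3$ or in a column $p\le n-4$. So the cokernel is $\bar E^2_{n+1,0}=H_{n+1}(\Gamma,\Lambda;\Z^w)$.
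\end{proof}

For $n\ge6$, every homomorphism $\Lambda\to\Gamma$ of finitely presented groups arises from a psc spin $n$-manifold with connected boundary. Indeed, a spin $2$-handlebody with fundamental group $\Lambda$ has a psc metric by \cite{Ga}, and its boundary also has fundamental group $\Lambda$. Interior surgeries in dimensions $0$ and $1$ then produce $\Gamma$. Our examples use torus bundles in the manner of Cappell and Shaneson \cite{CS}.

\begin{corollary}\label{cor:examples}
\begin{enumerate}
\item There is a compact spin $6$-manifold whose group of concordance classes of psc metrics is $\Z$.
\item For every odd $d\ge1$ there is a compact spin $6$-manifold with exactly $d$ concordance classes.
\item For each $6\le n\le10$ there are compact spin $n$-manifolds with a finite but arbitrarily large number of concordance classes.
\item For each $5\le n\le10$ there is a torus bundle $E^{n-2}$ over the circle such that the group of concordance classes on the closed manifold $S^2\times E$ has rank exactly one.
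\end{enumerate}
\end{corollary}

\begin{proof}
The homology of $G_A=\Z^k\rtimes_A\Z$ is computed by the Wang sequence from the maps $\wedge^jA-1$. Recall that $\Omega_q^{\Spin}=\Z,\Z/2,\Z/2,0,\Z$ for $q=0,\dots,4$. In each case $A$ is the companion matrix of the given polynomial.

(1) Take $x^2-3x+1$. Then $\det A=1$ and $\det(A-1)=-1$, so $\Lambda=G_A$ has the homology of $S^1\times S^2$. For the projection to $\Gamma=\Z$, the relative homology is $\Z$ in degrees $3$ and $4$ and zero otherwise. Hence $\Omega_7^{\Spin}(\B\Gamma,\B\Lambda)=\Z$.

(2) Take $x^3-bx^2+(b-1)x-1$ with $d=2b+1$. Then $\det A=1$, $\det(A-1)=1$ and $\det(A+1)=d$. Since $\wedge^2A$ is the inverse transpose of $A$, the group $\Gamma=G_A$ has the homology of $S^1\times S^3$. Its subgroup $\Lambda=(A+1)\Z^3\rtimes\Z$ is isomorphic to $\Gamma$ and has index $d$. The relative homology is $\Z/d$ in degrees $3$ and $4$ and zero otherwise. As $d$ is odd, $\Omega_7^{\Spin}(\B\Gamma,\B\Lambda)=\Z/d$.

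For (3) and (4) put $k=n-3$ and take $x^k-3x^{k-1}\pm1$. By Rouch\'e's theorem, $k-1$ of its roots lie in the open unit disc, and the product of all roots is $\pm1$. So no product of a proper non-empty subset of the roots has modulus one. Hence $\det(\wedge^jA-1)\ne0$ for $0<j<k$.

(3) Choose the sign so that $\det A=1$. Let $d$ be odd and prime to these determinants, and put $\Gamma=G_A$ and $\Lambda=d\Z^k\rtimes\Z$. We have $H_j(\Z^k,d\Z^k)=(\wedge^j\Z^k)/d^j$. On this group $\wedge^jA-1$ is invertible for $j<k$ and zero for $j=k$. So $H_*(\Gamma,\Lambda)$ is $\Z/d^k$ in degrees $k$ and $k+1$ and zero otherwise, and $\Omega^{\Spin}_{n+1}(\B\Gamma,\B\Lambda)=\Z/d^k$.

(4) Choose the sign so that $\det A=-1$, and let $E$ be the mapping torus of $A$ on $T^k$. Its orientation character is pulled back from the circle, and $H^*(E;\Q)=H^*(S^1;\Q)$. By Poincar\'e duality, $H_p(G_A;\Q^w)$ is $\Q$ for $p=n-3,n-2$ and zero otherwise. Theorem \ref{thm:main} applies with $S=\Q$, and $\Omega_{n+1}(B)\otimes\Q=\Q$.
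\end{proof}

When the fundamental groups have torsion, the same argument computes psc bordism groups which need not vanish.

\begin{theorem}\label{thm:torsion}
Let $6\le n\le10$, and let $Q'\to Q$ be a homomorphism of poly-$\Z$ groups with $H_p(Q,Q')=0$ for $p\le n-4$. Put $\Gamma=\Z/2\times Q$ and $\Lambda=\Z/2\times Q'$. Then
$$\Pos_n^{\Spin}(\B\Gamma,\B\Lambda)\cong H_{n-3}(Q,Q').$$
A psc spin $n$-manifold with connected boundary which realises $\Lambda\to\Gamma$ carries infinitely many bordism classes of psc metrics if and only if $H_{n-3}(Q,Q';\Q)\ne0$.
\end{theorem}

\begin{proof}
Apply Corollary \ref{cor:asm} to the trivial fibration over $\B Q$ with fibre $\B\Spin\times\B\Z/2$. By Proposition \ref{prop:low}, the spectral sequence is concentrated in $p\ge n-3$ and $q\ge3$, and $E^2_{n-3,3}=H_{n-3}(Q,Q')$. This proves the first statement.

By Proposition \ref{prop:torsor} and \eqref{eq:stolz}, the bordism classes on the manifold form a coset of the kernel of $\Pos_n\to\Omega_n$. This map factors through $H_{n-3}(Q,Q')\otimes\Omega_3^{\Spin}(\B\Z/2)$, which is finite. So the kernel has finite index in the finitely generated group $H_{n-3}(Q,Q')$.
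\end{proof}

\begin{remark}
For the pair in the proof of Corollary \ref{cor:examples}(1), the group in Theorem \ref{thm:torsion} is $\Z$. Here all torsion comes from the boundary, so there is no relative torsion in the sense of \cite{CSZ}. In the other direction, Corollary \ref{cor:examples}(3) with $n=7$ gives spin manifolds with many concordance classes but only one bordism class.
\end{remark}

\begin{remark}
Stolz's conjecture predicts that the index determines concordance classes after stabilisation by a Bott manifold \cite{St95}. For the spin manifolds of Theorem \ref{thm:main} with $S=\Z$, the answer is $K$-theoretic without any stabilisation. Indeed, $\Omega_q^{\Spin}\to ko_q$ is bijective for $q\le7$, so $\Omega_{n+1}^{\Spin}(\B\Gamma,\B\Lambda)\cong ko_{n+1}(\B\Gamma,\B\Lambda)$.
\end{remark}

\end{document}
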